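# Fixed points of ℓ₁-contractions in polynomial time, and equilibria of splittable congestion games

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time algorithm for approximating the fixed point of an arbitrary black-box ℓ₁-contraction of the cube. Previously only a polynomial query bound was known. Using the exchange argument of Harks and Timmermans, we deduce a polynomial-time algorithm for equilibria of atomic splittable polymatroid congestion games with player-specific convex costs. This was open even for parallel links. We also compute exact stable allocations in the integer Alkan–Gale model in polynomial time.

## 1. Results and previous work

Throughout, $\|\cdot\|$ is the ℓ₁ norm and $\chi_j$ is the $j$th unit vector. Real-valued functions are given by oracles that return any requested number of binary digits at a rational point. Running time counts bit operations and oracle calls.

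### Contractions

A map $f:[0,1]^d\to[0,1]^d$ is a *$(1-\gamma)$-contraction* if $\|f(x)-f(y)\|\le(1-\gamma)\|x-y\|$ for all $x,y$. It is *nonexpansive* if this holds with $\gamma=0$. The problem is to approximate the fixed point within $\varepsilon$ in time polynomial in $d$, $\log(1/\varepsilon)$ and $\log(1/\gamma)$.

Such algorithms are known for the analogous problem in ℓ₂ [2], in ℓ_p for even $p$ (Daskalakis, Farina and Zhang [3]), and in ℓ_∞ (OpenAI; see Fearnley [4]). For ℓ₁, the best results I know are the following.

- Haslebacher, Lill, Schnider and Weber [5] use polynomially many queries, but no polynomial-time way to compute their query points is known.
- The known running times are polynomial in $1/\varepsilon$ or $1/\gamma$, or exponential in a power of $d$; see [3, 6].
- Haslebacher [7] reduced the ARRIVAL problem to an ℓ₁-contraction. Fan and Kim [8] recently solved ARRIVAL in polynomial time. They use the fact that this particular map is a sum of explicit, order-preserving, one-variable functions with periodic increments.

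**Theorem 1.** Let $\varepsilon,\gamma\in(0,1)$ and $L=\log_2(2d/(\varepsilon\gamma))$. Given a $(1-\gamma)$-contraction of $[0,1]^d$ with fixed point $x^*$, a deterministic algorithm finds $x$ with $\|x-x^*\|\le\varepsilon$. It uses $O(d^6L^4)$ queries and time polynomial in $d$ and $L$.

For a nonexpansive map $f$, a point with $\|f(x)-x\|\le\varepsilon$ can be found in time polynomial in $d$ and $\log(1/\varepsilon)$.

No monotonicity, separability or smoothness is assumed. The improvement is in running time; the query bound of [5] remains smaller.

### Atomic splittable congestion games

There are $n$ players and a set $E$ of $m$ resources. Player $i$ has a normalized, monotone, submodular function $\rho_i$ and chooses a point of the base polytope

$$P_i=\{x_i\in\mathbb R_{\ge0}^E:\ x_i(U)\le\rho_i(U)\ \ \forall U\subseteq E,\ \ x_i(E)=\rho_i(E)\}.$$

Her cost is $\pi_i(x)=\sum_e x_{ie}\,c_{ie}(\sum_j x_{je})$. Routing on parallel links is the case in which every $P_i$ is a simplex.

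Exact polynomial algorithms are known for player-specific *affine* costs, on parallel links (Harks and Timmermans [9]) and on polymatroids (Harks [10]). For general convex costs, the parallel-link algorithms of Bhaskar and Lolakapuri [11] are exponential in $n$ or in $m$, and the polymatroid algorithm of [12] is pseudo-polynomial. On general networks the problem is PPAD-complete already for player-specific affine costs [13].

Assume that the $\rho_i$ are given by exact oracles with rational values of at most $\varphi$ bits. Let $D,\Lambda$ be positive integers with $D\ge\sum_i\rho_i(E)$.

**Theorem 2.** Suppose that each $c_{ie}:[0,D]\to[-\Lambda,\Lambda]$ is convex, nondecreasing and $\Lambda$-Lipschitz. For $\varepsilon\in(0,1)$, the following can be computed in time polynomial in $n,m,\varphi$ and $\log(D\Lambda/\varepsilon)$.

(a) A feasible profile at which no player can lower her cost by more than $\varepsilon$.

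(b) A feasible profile within distance $\varepsilon$ of the exact equilibrium, provided each derivative $c'_{ie}$ exists, is $\Lambda$-Lipschitz and is at least $1/\Lambda$.

The extra hypothesis in (b) corresponds to the smoothness assumption of [11].

### Exact integer fixed points

**Theorem 3.** Let $Q=\prod_{j=1}^d\{0,\dots,b_j\}$. A fixed point of an order-preserving, ℓ₁-nonexpansive map $f:Q\to Q$ can be found in time polynomial in $d$ and the bit length of $b$.

In Section 5 we deduce a polynomial algorithm for integer stable allocations in the model of Alkan and Gale [14]. To my knowledge, the previous algorithms are pseudo-polynomial unless the choice functions satisfy extra conditions; see Karzanov [15].

### Method and credit

Harks and Timmermans [1] prove uniqueness of equilibria with two devices. They sum the imbalance between two profiles over the cut formed by the overloaded resources. They then compare marginal costs along exchanges that are feasible at one profile and, in reverse, at the other.

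We use both devices for computation. The two-sided exchange turns the game into an ℓ₁-contraction (Section 4). The cut argument locates its fixed point $x^*$ (Section 3). If a box misses $x^*$ in every coordinate, then all its points have the same overloaded coordinates, so their residuals $f(x)-x$ cannot average to zero. A grid cell in which the residuals do average to zero therefore traps at least one coordinate of $x^*$, and we bisect all its sides.

Refining every coordinate because at least one refinement must be useful is the idea of Fan and Kim [8], and resembles Clarkson's algorithm [16]. Averaged residuals also appear in work on expected fixed points; see [3]. The main new step is an algorithm that finds a balanced average *inside a single cell*, for any nonexpansive map.

## 2. Finding a balanced cell

A *grid* is a product $G=G_1\times\dots\times G_d$ of finite sets with $\{0,1\}\subseteq G_j\subset[0,1]$. A *cell* is a box $\prod_j[a_j,b_j]$, where $a_j<b_j$ are consecutive in $G_j$. A *cloud* is a function $\mu:G\to\mathbb R_{\ge0}$ with total mass $|\mu|\le1$ whose support lies in one cell.

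**Proposition 4.** Let $f$ be nonexpansive, let $G$ be a rational grid with $|G_j|\le K$ for all $j$, and let $\eta=2^{-\ell}$ for an integer $\ell\ge1$. In time polynomial in $d,K,\ell$ and the bit length of the grid values, one can find a cloud $\mu$ with at most $2d+1$ support points such that

$$|\mu|\ge\tfrac12,\qquad \Big\|\sum_x\mu(x)\,(f(x)-x)\Big\|_\infty\le2\eta .$$

The number of queries is $O(d^4K\log^2(dK/\eta))$.

### 2.1 The algorithm

Let $k$ be the least positive integer with $2^k\ge96d^3K(k+1)/\eta$. Put $\xi=2^{-k}$ and $T=dK(k+1)$. Then $k=O(\log(dK/\eta))$, $\xi\le\eta$, and

$$6d\xi T\le\frac{\eta}{16d}.\tag{1}$$

For each queried point $x$, store a vector $\tilde f(x)\in[0,1]^d$ with $O(k)$ bits per coordinate and $\|\tilde f(x)-f(x)\|\le\xi$. The *residual* of a cloud is

$$w(\mu)=\sum_x\mu(x)\,(\tilde f(x)-x).$$

Start with unit mass at the origin, so that $\|w(\mu)\|_\infty\le1$. While $\|w(\mu)\|_\infty>\eta$, run a stage.

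**A stage.** At its start, fix

$$w^0=w(\mu),\qquad M=\|w^0\|_\infty,\qquad A=\{j:|w^0_j|\ge M/2\},\qquad s=\frac M{8d}.$$

Let $\sigma_j=\operatorname{sign}w^0_j$ for $j\in A$, and $\sigma_j=0$ otherwise. Set $\tau=0$ and repeat the following step until $\tau=s$.

**A step.**

1. *Trial moves.* For $j\in A$, let the *rear value* $r_j$ be the value of $x_j$ that minimizes $\sigma_jx_j$ on the support of $\mu$. Let $r'_j$ be the next element of $G_j$ in direction $\sigma_j$. Let $p_j$ be the mass of the slice $\{x_j=r_j\}$. Obtain $\mu^j$ from $\mu$ by changing coordinate $j$ to $r'_j$ at every point of this slice. Put
$$\lambda_j=p_j|r'_j-r_j|,\qquad u^j=w(\mu^j)-w(\mu)+\sigma_j\lambda_j\chi_j .$$

2. *Mix.* Define the $A\times A$ matrix
$$B_{ij}=(\lambda_j+3\xi)\,\delta_{ij}-\max(\sigma_iu^j_i,0).$$
Put $\beta=B^{-1}\mathbf 1$, $h=\min\{s-\tau,\ 1/\sum_j\beta_j\}$ and $\alpha=h\beta$. Form
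$$\nu=\Big(1-\sum_{j\in A}\alpha_j\Big)\mu+\sum_{j\in A}\alpha_j\mu^j,$$
and increase $\tau$ by $h$.

3. *Compress.* Find nonnegative weights on at most $2d+1$ support points of $\nu$ that preserve its total mass, its residual, and the mass of each slice $\{x_j=r_j\}$ for $j\in A$. Round each weight down to a multiple of $\xi$. This is the new $\mu$.

The compression imposes at most $2d+1$ linear equations, so a basic feasible solution has the required support size.

### 2.2 Analysis

**Lemma 5.** Suppose that $\mu$ is a cloud with $\sigma_jw_j(\mu)>0$ for all $j\in A$. Then the step is well defined and produces a cloud. The residual changes by $-h\sigma+q+\omega$, where

$$\sigma_jq_j\le0\ \text{ for all }j,\qquad \|q\|\le dh,\qquad \|\omega\|_\infty\le6d\xi .$$

*Proof.* If $\sigma_j=1$ and $r_j=1$, then every support point has $\tilde f_j(x)-x_j\le0$, contrary to $w_j(\mu)>0$. The case $\sigma_j=-1$, $r_j=0$ is symmetric. So $r'_j$ exists.

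For $j\in A$, every support point of $\mu$ and of the trial clouds has $x_j\in\{r_j,r'_j\}$. Coordinates outside $A$ acquire no new values. Hence all these points lie in one cell.

The vector $u^j$ is the $\mu$-weighted sum of the changes in $\tilde f$ at the moved points. Nonexpansiveness gives

$$\|u^j\|\le\lambda_j+2\xi.\tag{2}$$

Thus $B=(I-N)\operatorname{diag}(\lambda_j+3\xi)$, where $N\ge0$ has all column sums below $1$. Since $(I-N)^{-1}=\sum_{t\ge0}N^t$, the vector $\beta$ exists and is positive. So $\alpha\ge0$, $\sum_j\alpha_j\le1$, and $\nu$ is a cloud with $|\nu|=|\mu|$.

Split $u^j=v^j+q^j$, where $v^j$ keeps the entries with $\sigma_iu^j_i>0$ and $q^j$ keeps the others. Put $q=\sum_j\alpha_jq^j$. Then $\sigma_iq_i\le0$ for all $i$. By (2),

$$\|q^j\|=\|u^j\|-\|v^j\|\le\lambda_j+3\xi-\|v^j\|=\sum_{i\in A}B_{ij}.$$

As $B\alpha=h\mathbf 1$, it follows that $\|q\|\le|A|h\le dh$.

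Next,

$$w(\nu)-w(\mu)=q+\sum_{j\in A}\alpha_j\,(v^j-\sigma_j\lambda_j\chi_j).$$

The last sum vanishes outside $A$. Its coordinate $i\in A$ equals

$$\sigma_i\big(-(B\alpha)_i+3\xi\alpha_i\big)=-h\sigma_i+3\xi\alpha_i\sigma_i.$$

Finally, rounding removes mass at most $(2d+1)\xi$, and so changes each residual coordinate by at most that amount. The total error per coordinate is at most $(2d+4)\xi\le6d\xi$. ∎

**Lemma 6.** Every stage is well defined and has at most $T$ steps. It ends with $\|w(\mu)\|_\infty\le(1-\frac1{16d})M$.

*Proof.* Suppose that at most $T$ steps of the stage have been made. Summing Lemma 5, and using (1) and $M>\eta$, gives

$$w(\mu)=w^0-\tau\sigma+\bar q+\bar\omega,\qquad \sigma_j\bar q_j\le0,\quad\|\bar q\|\le ds,\quad\|\bar\omega\|_\infty\le s/2.\tag{3}$$

For $j\in A$ we obtain

$$\sigma_jw_j(\mu)\ge M/2-s-ds-s/2\ge3M/16>0.$$

By induction, the hypothesis of Lemma 5 holds throughout the first $T$ steps.

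We now count steps. Fix $j\in A$. The rear value $r_j$ moves only in direction $\sigma_j$, so steps are made at no more than $K-1$ different values of $r_j$.

The cloud $\mu^j$ has no mass on the slice $\{x_j=r_j\}$, while $\mu$ and every other trial cloud have mass $p_j$ there. Compression does not increase this mass. After the step it is therefore at most

$$(1-\alpha_j)p_j\le e^{-\alpha_j}p_j.$$

Consider a maximal run of steps with the same $r_j$. The slice has mass at most $1$ before the first of them. It has mass at least $\xi=2^{-k}$ before the last, because it is nonempty and all weights are multiples of $\xi$. So the sum of $\alpha_j$ over the run is at most $k\ln2+1\le k+1$.

Summing over runs and coordinates, the total of all $\alpha_j$ is at most $d(K-1)(k+1)<T$. Every step that does not end the stage has $\sum_j\alpha_j=1$. Hence the stage ends within $T$ steps.

At the end $\tau=s$. For $j\in A$, (3) gives $0<\sigma_jw_j(\mu)\le M-s/2$. For $j\notin A$, it gives

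$$|w_j(\mu)|\le M/2+ds+s/2\le 11M/16\le M-s/2.$$

Since $s/2=M/(16d)$, the lemma follows. ∎

*Proof of Proposition 4.* By Lemma 6 there are at most $16d\ell$ stages. By (1), the total mass lost in rounding is at most

$$16d\ell\cdot T\cdot3d\xi\le\ell\eta/2\le1/4.$$

At termination $\|w(\mu)\|_\infty\le\eta$. Replacing $\tilde f$ by $f$ adds at most $\xi\le\eta$.

There are at most $16d\ell T$ steps, each with at most $d(2d+1)$ queries. This gives the query bound.

Before each step, $\mu$ has at most $2d+1$ weights, each of $O(k)$ bits. So $B$ and $\beta$ have polynomial bit length, with a bound independent of the number of earlier steps. Until the stage ends, $\tau$ is a sum of at most $T$ numbers of the form $1/\sum_j\beta_j$, so it too has polynomial bit length. Each step solves one linear system and finds one basic feasible solution, and thus takes polynomial time. ∎

## 3. Proof of Theorem 1

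Let $f$ be a $(1-\gamma)$-contraction with fixed point $x^*$.

**Lemma 7 (cut lemma).** Let $\mu$ be as in Proposition 4, supported in the cell $\prod_j[a_j,b_j]$. At least one of the following holds.

(i) Some $j$ has $a_j<x^*_j<b_j$ and $b_j-a_j>\eta$.

(ii) Some support point $x$ has $\|x-x^*\|\le6d\eta/\gamma$.

*Proof.* Suppose that (i) fails. Put $\theta_j=1$ on the overloaded coordinates, those with $a_j\ge x^*_j$, and put $\theta_j=-1$ on the others.

Let $x$ lie in the cell. Then $\theta_j(x_j-x^*_j)=|x_j-x^*_j|$ unless $a_j<x^*_j<b_j$, in which case $|x_j-x^*_j|\le\eta$. Hence

$$\langle\theta,x-x^*\rangle\ge\|x-x^*\|-2d\eta .$$

Also $\langle\theta,f(x)-x^*\rangle\le\|f(x)-f(x^*)\|\le(1-\gamma)\|x-x^*\|$. Subtracting,

$$\langle\theta,x-f(x)\rangle\ge\gamma\|x-x^*\|-2d\eta .$$

Average this inequality with weights $\mu(x)/|\mu|$. Since $\theta$ does not depend on $x$, the left side averages to at most $4d\eta$. This gives (ii). ∎

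Let $\eta=2^{-\ell}$ be the largest power of two not exceeding $\varepsilon\gamma^2/(14d)$. Start with $G_j=\{0,1\}$ for all $j$, and run $d\ell+1$ rounds of the following.

1. Apply Proposition 4, and record the support points of the resulting cloud.
2. Take a cell $\prod_j[a_j,b_j]$ containing them. For every $j$ with $b_j-a_j>\eta$, add $(a_j+b_j)/2$ to $G_j$.

Whenever (i) holds for $j$, the grid interval with $x^*_j$ in its interior is halved. This can happen at most $\ell$ times for each $j$. So (ii) holds in some round, and some recorded point satisfies

$$\|f(x)-x\|\le2\|x-x^*\|\le12d\eta/\gamma.$$

Evaluate $\|f(x)-x\|$ within $\eta$ at all recorded points, and output a point with the smallest estimate. It satisfies $\|f(x)-x\|\le14d\eta/\gamma$. Therefore

$$\|x-x^*\|\le\|f(x)-x\|/\gamma\le\varepsilon .$$

All grid values are multiples of $\eta$, and every call has $K\le d\ell+2=O(dL)$. There are $O(dL)$ calls, each using $O(d^5L^3)$ queries and polynomial time. This proves the first statement.

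If $f$ is only nonexpansive, apply the algorithm to $g=(1-\gamma)f$ with $\gamma=\varepsilon/(2d)$ and accuracy $\varepsilon/4$. The output has $\|g(x)-x\|\le\varepsilon/2$, and $\|f(x)-g(x)\|\le\gamma d=\varepsilon/2$. ∎

By scaling, the theorem applies to any cube $[0,D]^d$, with time polynomial also in $\log D$.

## 4. Proof of Theorem 2

We use two known facts about a polymatroid base polytope $P$.

- **Two-sided exchange** ([1, Lemma 3.1], from Murota [17]). If $x,y\in P$ and $x_k>y_k$, then there are $l$ with $x_l<y_l$ and $\delta>0$ such that both $x+\delta(\chi_l-\chi_k)$ and $y+\delta(\chi_k-\chi_l)$ lie in $P$.
- **Quadratic minimization.** A separable, strictly convex quadratic with rational coefficients can be minimized exactly over $P$ in polynomial time, given a rational rank oracle. This is the decomposition algorithm of Fujishige and Groenevelt, combined with submodular function minimization [18, §8.2].

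### 4.1 A contraction on load vectors

Let $s_{ie}$ be nondecreasing functions on $[0,D]$, to be chosen below. They play the role of the slopes $c'_{ie}$. Assume that, for some $\Gamma\ge1$, all $c_{ie}$ and $s_{ie}$ are $\Gamma$-Lipschitz and $s_{ie}\ge1/\Gamma$.

For a conjectured load vector $z\in[0,D]^E$, define

$$X_i(z)=\arg\min_{x\in P_i}\ \sum_e\Big(c_{ie}(z_e)\,x_e+\tfrac12s_{ie}(z_e)\,x_e^2\Big).$$

Recovering strategies from total loads by a quadratic program is a known device, attributed to Swamy in [11].

The proof in [1] chains exchanges along a path, which requires a special class of polymatroids. We change one load at a time, and then a single exchange suffices.

**Lemma 8.** Let $z,z'\in[0,D]^E$ with $z'=z+t\chi_e$ and $t>0$. Put $x=X_i(z)$, $y=X_i(z')$ and $H=2\Gamma^2D$. Then $y_k\ge x_k$ for all $k\ne e$, and $0\le x_e-y_e\le Ht$.

*Proof.* The gradients at the two minimizers are

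$$g_k=c_{ik}(z_k)+s_{ik}(z_k)x_k,\qquad g'_k=c_{ik}(z'_k)+s_{ik}(z'_k)y_k.$$

Suppose that $x_k>y_k$, and take $l$ from the exchange property. Optimality of $x$ gives $g_k\le g_l$, and optimality of $y$ gives $g'_l\le g'_k$. Since $z_l\le z'_l$ and $0\le x_l<y_l$, we also have $g_l<g'_l$. Thus

$$g_k\le g_l<g'_l\le g'_k.$$

If $k\ne e$, then $z_k=z'_k$ and $x_k>y_k$ imply $g_k>g'_k$, a contradiction. So only coordinate $e$ can decrease. As $x(E)=y(E)$, we have $x_e\ge y_e$.

If $x_e>y_e$, then $g_e<g'_e$ and the Lipschitz bounds give

$$s_{ie}(z_e)(x_e-y_e)<\Gamma t+\Gamma ty_e\le2\Gamma Dt.$$

Now use $s_{ie}\ge1/\Gamma$. ∎

Put $\gamma=1/(1+nH)$ and

$$\Phi(z)=(1-\gamma)z+\gamma\sum_iX_i(z).$$

This maps $[0,D]^E$ into itself. By Lemma 8 and $1-\gamma=\gamma nH$, the vector $\Phi(z+t\chi_e)-\Phi(z)$ is nonnegative. Its coordinates sum to $(1-\gamma)t$, because each player's total is fixed. Changing coordinates one at a time shows that **$\Phi$ is a $(1-\gamma)$-contraction in ℓ₁**. (This passage from order and conservation to contraction is the principle of Crandall and Tartar [19].) In the same way, each $X_i$ is $2H$-Lipschitz.

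Let $z^*$ be the fixed point of $\Phi$, and put $x^*_i=X_i(z^*)$. Then $x^*$ is a feasible profile whose load vector is $z^*$.

To evaluate $x=X_i(z)$, approximate the numbers $c_{ie}(z_e)$ and $s_{ie}(z_e)$ within $\delta\le1/(2\Gamma)$, and solve the resulting quadratic program exactly. Call its solution $\tilde x\in P_i$. On $P_i$, the gradients of the two objectives differ by at most $2D\delta$ in each coordinate. Adding the two first-order optimality inequalities gives

$$\frac{\|\tilde x-x\|^2}{m\Gamma}\le\sum_es_{ie}(z_e)(\tilde x_e-x_e)^2\le2D\delta\,\|\tilde x-x\|.$$

So $\|\tilde x-x\|\le2m\Gamma D\delta$, and we have a polynomial-time oracle for $\Phi$.

Apply Theorem 1 to $\Phi$, and evaluate each $X_i$ at the output. This proves:

(∗) For any $\zeta\in(0,1)$, a feasible profile $x$ with $\sum_i\|x_i-x^*_i\|\le\zeta$ can be computed in time polynomial in $n,m,\varphi$ and $\log(D\Lambda\Gamma/\zeta)$.

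### 4.2 Part (b)

Take $s_{ie}=c'_{ie}$ and $\Gamma=\Lambda$. Since $c'_{ie}$ is Lipschitz, difference quotients evaluate it to any precision.

The cost $\pi_i$ is convex in $x_i$. Its partial derivatives are $c_{ie}(z_e)+c'_{ie}(z_e)x_{ie}$, where $z=\sum_jx_j$. So a profile is an equilibrium exactly when $x_i=X_i(z)$ for all $i$. Thus $x^*$ is the unique equilibrium, and (∗) proves (b). (Uniqueness for all polymatroids is due to Harks [10].)

### 4.3 Part (a)

Extend each cost $c=c_{ie}$ beyond $D$ with slope $\Lambda$. Put $h=\varepsilon/(2D(\Lambda+D))$ and define $s=s_{ie}$ by

$$s(z)=\frac{c(z+h)-c(z)}h+h .$$

By convexity $s$ is nondecreasing, and the assumptions of Section 4.1 hold with $\Gamma=2\Lambda/h$.

For $z,z+t\in[0,D]$ we have

$$c(z+t)-c(z)\ge s(z)\,t-h(\Lambda+D).\tag{4}$$

To see this, let $s_0=s(z)-h\in[0,\Lambda]$. If $t\notin(0,h)$, convexity bounds the left side below by $s_0t$. If $t\in(0,h)$, the left side is at least $0\ge s_0t-\Lambda h$. In both cases (4) follows from $ht\le hD$.

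Let player $i$ deviate from $x^*$ to $y_i$, and put $t_e=y_{ie}-x^*_{ie}$. Her cost changes by

$$\sum_e\Big(x^*_{ie}\big[c_{ie}(z^*_e+t_e)-c_{ie}(z^*_e)\big]+t_e\,c_{ie}(z^*_e+t_e)\Big).$$

Monotonicity gives $t_ec_{ie}(z^*_e+t_e)\ge t_ec_{ie}(z^*_e)$. Together with (4), this bounds the change below by

$$\sum_et_e\big(c_{ie}(z^*_e)+s_{ie}(z^*_e)x^*_{ie}\big)-hD(\Lambda+D).$$

The sum is nonnegative because $x^*_i=X_i(z^*)$. So no player can gain more than $\varepsilon/2$ at $x^*$.

Each $\pi_i$ is $2D\Lambda$-Lipschitz in the profile. Applying (∗) with $\zeta=\varepsilon/(8D\Lambda)$ therefore changes the gain from any deviation by at most $\varepsilon/2$. This proves (a). ∎

## 5. Integer fixed points and stable allocations

*Proof of Theorem 3.* Let $N=\max_jb_j$, and write $\wedge$ for the coordinatewise minimum. Replacing $f(x)$ by $f(x\wedge b)$ extends $f$ to $\{0,\dots,N\}^d$. This preserves both hypotheses and the set of fixed points. For $x\in[0,N]^d$ define

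$$\hat f(x)=\int_0^1f(\lfloor x+t\mathbf 1\rfloor)\,dt.$$

At most $d+1$ points occur in this integral, so $\hat f$ can be evaluated exactly. It is nonexpansive, because $\int_0^1|\lfloor a+t\rfloor-\lfloor a'+t\rfloor|\,dt=|a-a'|$.

Use Theorem 1 to find $x$ with $\|\hat f(x)-x\|\le\eta:=1/(4d+4)$. We show that one of the points $\lfloor x+t\mathbf 1\rfloor$, $t\in[0,1)$, is a fixed point of $f$. The algorithm tests them all.

Starting from $\lfloor x\rfloor$, round up the non-integer coordinates of $x$ one at a time, in order of decreasing fractional part. This chain contains all the points in question. When coordinate $j$ is raised, the hypotheses force $f$ to change by $0$ or by a unit vector $\chi_i$. In the second case draw an arc $j\to i$.

Let $W_{ij}=1$ if $j\to i$ is an arc, and $W_{ij}=0$ otherwise. On the chain, $f(y)=Wy+a$ for an integer vector $a$. Averaging gives $\hat f(x)=Wx+a$. Write $r(y)=Wy+a-y$.

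Every node has at most one outgoing arc. Loops count as cycles. Let $T_i$ be the set of nodes, including $i$, that reach $i$ without using an arc of a cycle. If $i$ lies on a cycle, let $p(i)$ be its predecessor on that cycle. Otherwise let $p(i)=0$, with the convention that coordinate $0$ of every vector is $0$. Summing over $T_i$ cancels all other variables:

$$S_i(y):=\sum_{k\in T_i}r_k(y)=a(T_i)+y_{p(i)}-y_i .$$

In particular, $|S_i(x)|\le\|r(x)\|\le\eta$.

Choose $t\in[0,1)$ such that each of $x_0+t,\dots,x_d+t$ is at distance more than $\eta$ from the integers. This is possible since $2\eta(d+1)<1$. The numbers $x_i+t$ and $a(T_i)+x_{p(i)}+t$ differ by at most $\eta$, so they have the same floor. Hence $y=\lfloor x+t\mathbf 1\rfloor$ satisfies $S_i(y)=0$ for every $i$.

Finally, $r_i(y)=S_i(y)-\sum_jS_j(y)$, where the sum is over the non-cycle arcs $j\to i$. So $r(y)=0$, that is, $f(y)=y$. ∎

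In the integer Alkan–Gale model, the coordinates of $Q$ are the edges of a bipartite graph, with capacities $b$. Combining the choices of the agents on each side gives two functions $C_1,C_2:Q\to Q$. Each satisfies $C(x)\le x$ and, for all $y\le x$:

- *consistency:* $C(x)\le y$ implies $C(y)=C(x)$;
- *substitutability:* $C(x)\wedge y\le C(y)$;
- *size monotonicity:* $\|C(y)\|\le\|C(x)\|$.

An allocation $z\in Q$ is *stable* if $C_1(z)=C_2(z)=z$ and no edge blocks it. An edge $e$ *blocks* if $z_e<b_e$ and $C_k(z+\chi_e)_e>z_e$ for both $k=1,2$.

**Corollary 9.** Given oracles for the choice functions, a stable allocation can be found in time polynomial in the number of edges and the bit length of $b$.

*Proof.* We use Fleiner's fixed-point formulation [20]. Let $R_k(x)=x-C_k(x)$. Substitutability gives $C_k(y+\chi_e)\le C_k(y)+\chi_e$, so $R_k(y+\chi_e)\ge R_k(y)$. By size monotonicity, this increase has norm at most $1$. Thus each $R_k$ is order-preserving and nonexpansive, and so is

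$$f(x)=b-R_2(b-R_1(x)).$$

Find a fixed point $x$ by Theorem 3, and put $y=b-R_1(x)$. Then

$$z:=x+y-b=C_1(x)=C_2(y).$$

Consistency gives $C_1(z)=C_2(z)=z$.

If $z_e<b_e$, then $x_e+y_e>2z_e$, so $x_e>z_e$ or $y_e>z_e$. In the first case $C_1(x)\le z+\chi_e\le x$, and consistency gives $C_1(z+\chi_e)=z$. The second case is symmetric. So no edge blocks. ∎
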